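\documentclass[a4paper,12pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Rn}{\mathbb{R}^{n}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\e}{\varepsilon}

\begin{document}
\title[Interior points of typical self-affine sets]{Interior points of typical self-affine sets, projections and intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $T_1,\dots,T_m$ be commuting invertible linear maps of $\Rn$ with norms less than $1/2$. If $\sum_i|\det T_i|>1$, then the attractor of the maps $T_ix+a_i$ has interior points for an open set of translations $(a_1,\dots,a_m)$ of full measure. The threshold is sharp, and the best previous condition was $\sum_i|\det T_i|^2>1$. If a self-similar set has finitely many rotations and dimension greater than $n$, then almost all of its linear images in $\Rn$ have interior points. For such sets the expected lower bounds for plane sections and intersections hold for every translation in some ball.
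\end{abstract}

\maketitle

\section{Introduction}

Throughout, $n\geq 2$. We write $\dim$ for Hausdorff dimension, $|E|$ for the Lebesgue measure of a set $E$, and $\|\cdot\|$ for the Euclidean operator norm. Given invertible linear contractions $T_1,\dots,T_m$ of $\Rn$ and $a=(a_1,\dots,a_m)\in\R^{mn}$, let $K(a)$ be the non-empty compact set satisfying $K(a)=\bigcup_i(T_iK(a)+a_i)$. Our main result is the following.

\begin{thm}\label{main}
Suppose that $\|T_i\|<1/2$ for all $i$, that
\begin{equation}\label{det}
\sum_{i=1}^m|\det T_i|>1,
\end{equation}
and that one of the following holds:

(a) the maps $T_i$ commute;

(b) the maps $T_i$ are similarities, and the group generated by their orthogonal parts has an abelian subgroup of finite index.

Then there is an open set $G\subset\R^{mn}$ of full measure such that $K(a)$ has interior points for $a\in G$. For each $a\in G$ this remains true after all sufficiently small perturbations of the $a_i$ and the $T_i$, whether or not they preserve (a) or (b).
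\end{thm}

All systems of planar similarities satisfy (b). If the sum in \eqref{det} is less than $1$, then $|K(a)|=0$ for every $a$, so the threshold cannot be lowered.

Falconer \cite{F} computed $\dim K(a)$ for almost all $a$, and Solomyak \cite{So} relaxed his bound on the norms to $1/2$. Jordan, Pollicott and Simon \cite{JPS} proved that \eqref{det} gives $|K(a)|>0$ for almost all $a$. Whether it also gives interior points is the problem studied by Feng and Feng \cite{FF}. For commuting maps, and for similarities, they obtained interior points when $\sum_i|\det T_i|^2>1$. For $m$ similarities of equal ratio this asks for similarity dimension greater than $2n$, whereas \eqref{det} asks for dimension greater than $n$. Theorem \ref{main} settles the problem for commuting maps and for planar similarities. We do not settle it for arbitrary matrices.

There is a similar gap for projections. A Borel set of dimension greater than $n$ projects onto a set of positive measure in almost every $n$-plane. The theorem of Peres and Schlag \cite{PS} gives interior points when the dimension is greater than $2n$. We close this gap for self-similar sets \emph{with finitely many rotations}, meaning that the orthogonal parts of the defining similarities generate a finite group. No separation is assumed.

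\begin{thm}\label{proj}
Let $K\subset\R^N$ be a self-similar set with finitely many rotations and let $0\leq u<\dim K-n$. Then for every $P$ in an open set of linear maps $\R^N\to\Rn$ of full measure there is a ball $D\subset P(K)$ such that
$$\dim K\cap P^{-1}\{z\}\geq u\quad\text{for all } z\in D.$$
\end{thm}

The intersection theorems of Kahane \cite{K} and Mattila \cite{M1,M2} give a lower bound for $\dim A\cap(g(B)+z)$ for a set of $z$ of positive measure. Theorem \ref{proj} yields a version in which this set contains a ball.

\begin{thm}\label{inter}
Let $A\subset\Rn$ be a self-similar set with finitely many rotations and let $0\leq u<2\dim A-n$. Then for every $g$ in an open subset of $GL(n)$ of full measure, the set
$$\{z\in\Rn:\dim A\cap(g(A)+z)\geq u\}$$
has interior points.
\end{thm}

The method uses a transversality bound resembling one in \cite{M2}. There the energies of intersection measures are integrated over the translations and over a measure $\theta$ on the transformations, and $\theta$ enters only through an upper bound for $\theta(\{g:|x-g(z)|<r\})$. Applied once, such a bound gives $L^2$ information, which says nothing about an individual translation. We apply it inside every small cell of the parameter space. Pairs of points which separate at different scales then impose essentially independent conditions on the parameter, and the gains multiply. The product is just small enough to control all translations at once. A convolution argument provides the remaining margin.

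\section{Preliminaries}

We write $X\lesssim Y$ for $X\leq CY$. The constants may depend on the family considered, on a bound for $|a|$, and on other fixed parameters, but never on the lengths $h,k,l,L$. The closed unit ball of any Euclidean space is denoted by $B$, and $\widehat\mu(\xi)=\int e^{-2\pi i\xi\cdot x}\,d\mu x$.

Let $T$ and $S$ be invertible linear maps of $\Rn$ and $\R^p$, respectively, both of norm less than $1$. Let $W$ be a finite alphabet, and let $x_w:\R^p\to\Rn$, $w\in W$, be linear maps. For a word $w=w_1\dots w_k\in W^k$ put
$$x_w=\sum_{j=1}^kT^{j-1}x_{w_j}.$$
Thus $z\mapsto T^kz+x_w(a)$ is the composition of the maps $z\mapsto Tz+x_{w_j}(a)$, and $|x_w(a)|\lesssim1$. Set
$$\chi=-\log|\det T|,\qquad \lambda=\log\#W-\chi.$$
We call the family \emph{admissible} if $\lambda>0$ and there is a constant $C_0$ with the following property. For all words $w,w'$ of equal length with different first letters, and all $k\geq0$,
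\begin{equation}\label{adm}
\begin{gathered}
T^{-k}(x_w-x_{w'})S^k\ \text{ has norm at most } C_0\\
\text{and has a right inverse of norm at most } C_0.
\end{gathered}
\end{equation}
In Sections 2--4 the family is assumed to be admissible.

Suppose that distinct words $w,w'$ of equal length have exactly $i$ initial letters in common. Then $x_w-x_{w'}=T^iy$ with $y$ as in \eqref{adm}, so
\begin{equation}\label{lip}
(x_w-x_{w'})(S^kB)\subset C_0T^kB.
\end{equation}
Moreover, for $l\geq i$, $a_0\in\R^p$ and fixed $C$,
\begin{equation}\label{trans}
|\{a\in a_0+CS^kB:(x_w-x_{w'})(a)\in CT^{k+l}B\}|\lesssim e^{-\chi(l-i)}|\det S|^k.
\end{equation}
Indeed, if $a=a_0+S^kb$, the condition says that $T^{-k}yS^kb$ lies in a fixed translate of $CT^{l-i}B$. Inequality \eqref{trans} is our localized counterpart of the hypothesis on $\theta$ in \cite{M2}.

A \emph{$k$-cell} of $\Rn$ is a set $T^k(j+[0,1)^n)$ with $j\in\mathbb Z^n$. The $k$-cells of $\R^p$ are defined in the same way using $S$. A translate of $CT^kB$ meets boundedly many $k$-cells, and a $k$-cell is covered by boundedly many translates of $T^kB$. Define
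$$N_a(k,l,z)=\#\{w\in W^k:x_w(a)\in z+T^{k+l}B\},\qquad M_a(k,l)=\max_zN_a(k,l,z).$$
Splitting a word into two parts, and covering $B$ by $\lesssim e^{\chi l}$ translates of $T^lB$, we get respectively
\begin{gather}
M_a(k+k',l)\lesssim M_a(k,0)M_a(k',l),\label{sub}\\
M_a(k,l)\leq M_a(k,0)\lesssim e^{\chi l}M_a(k,l).\label{cover}
\end{gather}
By \eqref{sub} the limit
$$\beta(a)=\lim_{k\to\infty}\frac1k\log M_a(k,0)$$
exists. We have $\beta(a)\geq\lambda$, because a bounded set meets $\lesssim e^{\chi k}$ $k$-cells. A second exponent measures how the points $x_w(a)$ spread inside a cell:
$$\kappa(a)=\sup_{R\in\mathbb N}\ \liminf_{l\to\infty}\frac{\beta(a)Rl-\log M_a(Rl,l)}{l}.$$
By \eqref{cover}, $0\leq\kappa(a)\leq\chi$. Our goal is to show that $\beta(a)=\lambda$ and $\kappa(a)=\chi$ typically.

We also need a large deviation estimate of Erd\H os--Kahane type. For self-similar measures on the line it is due to Kaufman \cite{Ka} and Tsujii \cite{Ts}.

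\begin{lm}\label{EK}
Let $d_1,d_2,\dots$ be chosen independently and uniformly from a finite list of points of $\Rn$ which do not all lie in one hyperplane. Let $\sigma_L$ be the distribution of $\sum_{j=1}^LT^{j-1}d_j$. For every $\gamma>0$ there is $\tau>0$ such that
$$|\{\xi\in\Rn:|T^{*L}\xi|\leq1,\ |\widehat{\sigma_L}(\xi)|\geq e^{-\tau L}\}|\lesssim e^{\gamma L}.$$
\end{lm}

\begin{proof}
Choose a basis of $\Rn$ consisting of differences of points of the list, and let $\Gamma$ be the dual lattice. Fix $\rho>0$ so that $2\rho(1+\|T^{-1}\|)$ is less than the minimal distance in $\Gamma$. There is $c>0$ such that $|\widehat{\sigma_1}|\leq e^{-c}$ at all points at distance at least $\rho$ from $\Gamma$.

Put $\xi_j=T^{*j}\xi$, and let $g_j\in\Gamma$ be a point nearest to $\xi_j$. We have $\widehat{\sigma_L}(\xi)=\prod_{j<L}\widehat{\sigma_1}(\xi_j)$. So for $\xi$ in our set, at most $\tau L/c$ indices $j<L$ satisfy $|\xi_j-g_j|\geq\rho$. Fix the set of these indices. There are boundedly many choices of $g_L$. Given $g_{j+1}$, there are boundedly many choices of $g_j$, and at most one if both $|\xi_j-g_j|$ and $|\xi_{j+1}-g_{j+1}|$ are less than $\rho$. The number of possible $g_0$ is therefore
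$$\lesssim\sum_{i\leq\tau L/c}\binom LiC^{2i},$$
which is $\lesssim e^{\gamma L}$ for small $\tau$. Finally, $|\xi-g_0|\lesssim1$.
\end{proof}

\section{Points of concentration}

Given positive integers $q,J$ and $h$, we put
$$l=qh,\qquad L=Jl.$$
We shall fix $q$ and $J$ and let $h\to\infty$. For $\kappa\geq0$ let
$$Z_a(\kappa)=\{z\in\Rn:N_a(L,l,z)\geq e^{\beta(a)L-\kappa l}\},$$
and let $\zeta_a(\kappa)$ be the number of $L$-cells meeting $Z_a(\kappa)$. The main step is the following upper bound.

\begin{lm}\label{upper}
Let $\kappa\geq0$ and $\eta>0$. If $q$ is large enough, and $J$ is large enough depending also on $q$, then for almost all $a\in\R^p$,
$$\zeta_a(\kappa)\leq e^{(\kappa+\lambda-\beta(a)+\eta)L}\quad\text{for all large } h.$$
\end{lm}

\begin{proof}
Choose $q$ with $(\chi+2)/q\leq\eta/4$. Let $J_0$ be the smallest integer with $J_0\geq2(\kappa q+1)/\lambda$, and choose $J>J_0$ with $(\chi J_0+\kappa)/J\leq\eta/4$. Put $\e=1/(2qJ)$, so that $2\e L=h$ and $\e\leq\eta/4$.

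Fix a ball $U\subset\R^p$ and a number $\beta\in\{\lambda,\lambda+\e/2,\lambda+\e,\dots\}$. It suffices to consider those $a\in U$ for which $\beta\leq\beta(a)<\beta+\e/2$. Each of them belongs, for all large $h$, to the Borel set
$$G_h=\{a\in U:M_a(h,0)\leq e^{(\beta+\e)h}\}.$$
From now on $h$ is large. By \eqref{sub},
\begin{equation}\label{coarse}
M_a(k,0)\leq e^{\beta k+h}\quad\text{for } a\in G_h \text{ and } k=h,2h,\dots,L.
\end{equation}

For $v\in W^L$ and $0\leq j<J$, let $X_j(v,a)$ be the number of words $v'\in W^L$ which agree with $v$ in the first $jl$ letters, but not in the first $jl+h$ letters, and which satisfy
$$x_{v'}(a)-x_v(a)\in2T^{L+l}B.$$
We say that $v$ is \emph{crowded} for $a$ if
\begin{equation}\label{crowded}
X_j(v,a)\geq s_j:=\tfrac12e^{\beta(L-jl)-\kappa l-h}
\end{equation}
for at least $J-J_0$ indices $j$.

\smallskip
\emph{Step 1. If $a\in G_h$ and $N_a(L,l,z)\geq e^{\beta L-\kappa l}$, then at least half of the words counted in $N_a(L,l,z)$ are crowded for $a$.}

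Let $F$ be the set of these words. For $v\in F$ and $0\leq i\leq qJ$, let $\phi_i(v)$ be the number of words of $F$ which agree with $v$ in the first $ih$ letters. Then $\phi_0=\#F$ and $\phi_{qJ}=1$.

Once the first $ih$ letters of a word of $F$ are given, the next block $b\in W^h$ has $x_b(a)$ in a fixed translate of $CT^hB$. So there are $\lesssim e^{(\beta+\e)h}$ possible blocks. Hence, for each $i$, the inequality
\begin{equation}\label{drop}
\phi_{i+1}(v)\geq e^{-(\beta+2\e)h}\phi_i(v)
\end{equation}
fails for $\lesssim e^{-\e h}\#F$ words $v\in F$. Thus at least half of the words of $F$ satisfy \eqref{drop} for all $i<qJ$. Let $v$ be one of them. Iterating \eqref{drop} gives
$$\phi_i(v)\geq e^{\beta(L-ih)-\kappa l-h}.$$
Let $I$ be the number of indices $i$ with $\phi_{i+1}(v)>\phi_i(v)/2$. Using \eqref{drop} for the other indices, we get
$$1=\phi_{qJ}(v)\geq e^{-\kappa l-h}(e^{\beta h}/2)^I.$$
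Since $\beta h-\log2\geq\lambda h/2$, this gives $I\leq J_0$. If $i=jq$ is not one of these $I$ indices, then
$$X_j(v,a)\geq\phi_i(v)-\phi_{i+1}(v)\geq\phi_i(v)/2\geq s_j.$$
So $v$ is crowded.

\smallskip
\emph{Step 2. For every $v\in W^L$,}
\begin{equation}\label{prob}
|\{a\in G_h:v\text{ is crowded for }a\}|\lesssim e^{(\kappa-\chi)L+\chi J_0l+(\chi+2)Jh}.
\end{equation}

Fix a set $\mathcal J$ of $J-J_0$ indices, and let $E$ be the set of $a\in G_h$ which satisfy \eqref{crowded} for all $j\in\mathcal J$. Let $m_k$ be the total measure of the $k$-cells of $\R^p$ meeting $E$. A $(k+l)$-cell which meets a $k$-cell containing $a_0$ lies in $a_0+CS^kB$. Consequently $m_l\lesssim1$ and $m_{k+l}\lesssim m_k$. We claim that
\begin{equation}\label{gain}
m_{k+l}\lesssim e^{(\kappa-\chi)l+(\chi+2)h}\,m_k\quad\text{if } k=L-jl,\ j\in\mathcal J.
\end{equation}

Let $w$ consist of the last $k$ letters of $v$. Let $Q$ be a $k$-cell meeting $E$, and choose $a_0\in E\cap Q$. Suppose that a $(k+l)$-cell $Q'$ contains a point $a\in E\cap Q$. Then there are at least $s_j$ words $w'\in W^k$ which differ from $w$ within the first $h$ letters and satisfy $(x_{w'}-x_w)(a)\in2T^{k+l}B$. By \eqref{lip}, each of them has the two properties
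\begin{gather*}
(x_{w'}-x_w)(a_0)\in CT^kB,\\
Q'\subset H_{w'}:=\{b\in a_0+CS^kB:(x_{w'}-x_w)(b)\in CT^{k+l}B\}.
\end{gather*}
The first property does not involve $Q'$, and by \eqref{coarse} it holds for $\lesssim e^{\beta k+h}$ words $w'$. By \eqref{trans}, $|H_{w'}|\lesssim e^{-\chi(l-h)}|Q|$. Hence the union of all such cells $Q'$ has measure
$$\lesssim s_j^{-1}e^{\beta k+h}e^{-\chi(l-h)}|Q|\lesssim e^{(\kappa-\chi)l+(\chi+2)h}|Q|.$$
Summing over $Q$ proves \eqref{gain}. Now multiply the estimates for $k=l,2l,\dots,L$, use $|E|\leq m_{L+l}$, and sum over the boundedly many sets $\mathcal J$. This gives \eqref{prob}.

\smallskip
To finish, let $Y_h(a)$ be the number of words crowded for $a$. Since $\#W^L=e^{(\lambda+\chi)L}$, \eqref{prob} gives
$$\int_{G_h}Y_h(a)\,da\lesssim e^{(\kappa+\lambda)L+\chi J_0l+(\chi+2)Jh}.$$
Choose a point $z$ of $Z_a(\kappa)$ in each $L$-cell which meets this set. A word is counted in $N_a(L,l,z)$ for boundedly many of these points. Since $\beta(a)\geq\beta$, Step 1 gives $\zeta_a(\kappa)\lesssim Y_h(a)e^{-\beta L+\kappa l}$. By the choice of $q$ and $J$, Chebyshev's inequality and the Borel--Cantelli lemma,
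$$\zeta_a(\kappa)\leq e^{(\kappa+\lambda-\beta+3\eta/4)L}$$
for almost all $a$ under consideration and all large $h$. As $\beta(a)-\beta<\eta/4$, the lemma follows.
\end{proof}

In the other direction, one point of concentration for long words produces many for shorter words.

\begin{lm}\label{lower}
Let $a\in\R^p$, $\kappa>\kappa(a)$ and $\eta>0$, and let $q,J$ be arbitrary. Then
$$\zeta_a(\kappa)\geq e^{(\kappa(a)-\eta)L-\kappa l}\quad\text{for infinitely many } h.$$
\end{lm}

\begin{proof}
Write $\beta=\beta(a)$. Choose $R$ so that for all large $L$,
\begin{equation}\label{spread}
M_a(RL,L)\leq e^{\beta RL-(\kappa(a)-\eta/2)L}.
\end{equation}
Let $\kappa(a)<\kappa'<\kappa$. We apply the definition of $\kappa(a)$ with $(R+1)J$ in place of $R$. For infinitely many $h$ it gives a point $z$ with
$$N_a(RL+L,l,z)\gtrsim e^{\beta(R+1)L-\kappa'l}.$$
Here we have rounded $l$ down to a multiple of $q$, which by \eqref{sub} costs only a constant factor. Now
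$$N_a(RL+L,l,z)=\sum_{w\in W^{RL}}N_a(L,l,z_w),\qquad z_w=T^{-RL}(z-x_w(a)).$$
A term can be non-zero only if $|z_w|\lesssim1$, and this happens for $\lesssim M_a(RL,0)=e^{\beta RL+o(h)}$ words. Hence the terms with $z_w\notin Z_a(\kappa)$ contribute less than half of the sum when $h$ is large. Every term is at most $M_a(L,0)=e^{\beta L+o(h)}$. So at least $e^{\beta RL-\kappa l}$ words have $z_w\in Z_a(\kappa)$. Any one $L$-cell contains $z_w$ for $\lesssim M_a(RL,L)$ words, and \eqref{spread} completes the proof.
\end{proof}

When $\beta(a)=\lambda$, the two lemmas give the same exponent. To separate them we use a convolution structure. We say that the family \emph{splits} if $W=W'\times W''$ and $x_{(w',w'')}=x_{w'}+x_{w''}$, where
\begin{itemize}
\item the family $(x_{w'})_{w'\in W'}$ is admissible with the same $T$ and $S$;
\item for almost all $a$, the points $x_{w''}(a)$, $w''\in W''$, do not all lie in one hyperplane.
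\end{itemize}

\begin{thm}\label{exponents}
(a) For almost all $a$, $\beta(a)=\lambda$.

(b) If the family splits, then $\kappa(a)=\chi$ for almost all $a$.

(c) For all large $r$, the family $(x_w)_{w\in W^r}$, with $T^r$ and $S^r$ in place of $T$ and $S$, is admissible and splits.
\end{thm}

\begin{proof}
(a) For almost all $a$, Lemma \ref{upper} holds simultaneously for all rational $\kappa,\eta$ and all $q,J$ allowed there. If $\kappa>\kappa(a)$, Lemma \ref{lower} then gives
$$\kappa(a)-\eta-\kappa/J\leq\kappa+\lambda-\beta(a)+\eta.$$
Letting $J\to\infty$, $\eta\to0$ and $\kappa\to\kappa(a)$, we obtain $\beta(a)\leq\lambda$.

(b) Primes will refer to the family indexed by $W'$, so that $\lambda'=\lambda-\log\#W''$. Fix $a$ such that $\beta(a)=\lambda$, $\beta'(a)=\lambda'$, the points $x_{w''}(a)$ do not lie in a hyperplane, and Lemma \ref{upper} holds for $W'$ with all rational parameters. Almost all $a$ have these properties. Suppose that $\gamma=\chi-\kappa(a)>0$.

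Let $\sigma_L$ and $\tau$ be given by Lemma \ref{EK} for the points $x_{w''}(a)$, with $\gamma/2$ in place of $\gamma$. Choose rational numbers $\eta>0$ and $\kappa$ with
$$7\eta<2\tau,\qquad 20\eta<\gamma,\qquad \kappa(a)<\kappa<\kappa(a)+\eta,$$
and put $\kappa'=\kappa+\eta$. Choose $q,J$ as in Lemma \ref{upper} for $W'$, $\kappa'$ and $\eta$, and so that $\kappa'l\leq\eta L$. By the two lemmas, for infinitely many $h$,
\begin{equation}\label{two}
e^{-\chi L}\zeta_a(\kappa)\geq e^{-(\gamma+2\eta)L},\qquad e^{-\chi L}\zeta_a'(\kappa')\leq e^{-(\gamma-3\eta)L}.
\end{equation}

Let $z\in Z_a(\kappa)$. Then
$$\int N_a'(L,l,z-y)\,d\sigma_Ly=(\#W'')^{-L}N_a(L,l,z)\geq e^{\lambda'L-\kappa l}.$$
The integrand is at most $M_a'(L,0)=e^{\lambda'L+o(h)}$, and it is less than $e^{\lambda'L-\kappa'l}$ unless $z-y\in Z_a'(\kappa')$. For large $h$ it follows that
\begin{equation}\label{many}
\sigma_L(\{y:z-y\in Z_a'(\kappa')\})\geq e^{-\kappa'l}\geq e^{-\eta L}.
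\end{equation}

Take a Schwartz function $\varphi\geq0$ such that $\varphi\geq1$ on $[-2,2]^n$ and $\widehat\varphi$ is supported in $B$. Put
$$f(z)=\sum_Q\varphi(T^{-L}(z-z_Q)),$$
where $Q$ runs over the $L$-cells meeting $Z_a'(\kappa')$ and $z_Q$ is the centre of $Q$. Then $\|f\|_\infty\lesssim1$, and by \eqref{two}, $\|f\|_1\lesssim e^{-(\gamma-3\eta)L}$. By \eqref{many}, $f*\sigma_L\geq e^{-\eta L}$ on every $L$-cell meeting $Z_a(\kappa)$. Also, $\widehat f$ is supported where $|T^{*L}\xi|\leq1$. Hence \eqref{two}, Plancherel's theorem and Lemma \ref{EK} give
\begin{align*}
e^{-(\gamma+4\eta)L}\leq\|f*\sigma_L\|_2^2&\lesssim e^{-2\tau L}\|f\|_2^2+e^{\gamma L/2}\|f\|_1^2\\
&\lesssim e^{-(\gamma+2\tau-3\eta)L}+e^{-(3\gamma/2-6\eta)L}.
\end{align*}
By the choice of $\eta$ this is impossible for large $L$.

(c) Put $W'=W^{r-n}$ and $W''=W^n$, and write $x_{w'w''}=x_{w'}+T^{r-n}x_{w''}$. A word over $W^r$ is also a word over $W$. A word over $W'$ becomes one when we append a fixed element of $W''$ to each letter, and this does not change the differences. In both cases, two words with different first letters give a difference $T^iy$ with $i<r$ and $y$ as in \eqref{adm}. So both families satisfy \eqref{adm} with $T^r$ and $S^r$. Their exponents are $r\lambda$ and $r\lambda-n\log\#W$, which are positive for large $r$.

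Suppose that the points $x_w(a)$, $w\in W^n$, lie in a hyperplane. Then the vectors $T^j(x_w(a)-x_{w'}(a))$, where $0\leq j<n$ and $w,w'\in W$, span a proper subspace. This subspace is $T$-invariant by the Cayley--Hamilton theorem. Thus for every $k$ the points $x_w(a)$, $w\in W^k$, lie in a bounded part of a hyperplane, which meets $\lesssim\|T\|^ke^{\chi k}$ $k$-cells. Hence $\beta(a)\geq\lambda-\log\|T\|>\lambda$. By (a) this happens only for a null set of $a$.
\end{proof}

\section{Proof of Theorem \ref{main}}

Let $\mu_{a,k}$ be the distribution of $x_w(a)$ for a uniformly chosen $w\in W^k$. These measures converge weakly to a self-affine measure $\mu_a$.

\begin{thm}\label{density}
For an admissible family and almost all $a\in\R^p$, the measure $\mu_a$ has a H\"older continuous density. Moreover, there are an open ball $D$ and an integer $k\geq1$ such that
\begin{equation}\label{covering}
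\overline D\subset\bigcup_{w\in W^k}(T^kD+x_w(a)).
\end{equation}
\end{thm}

\begin{proof}
Passing from $W$ to $W^r$ does not change $\mu_a$. By Theorem \ref{exponents} we may therefore assume that $\beta(a)=\lambda$ and $\kappa(a)=\chi$ for almost all $a$.

We first estimate an averaged energy (compare \cite{M2}). Let $\omega(\xi)=|\xi|^2(1+|\xi|)^{-n-3}$ and
$$I_l(a)=\int|\widehat{\mu_{a,l}}(\xi)|^2\,\omega(T^{*l}\xi)\,d\xi.$$
Let $\theta$ be the Gaussian measure $e^{-\pi|a|^2}\,da$ on $\R^p$. If distinct words $w,w'\in W^l$ have exactly $i$ initial letters in common, then by \eqref{adm},
$$\int e^{-2\pi\sqrt{-1}\,\xi\cdot(x_w-x_{w'})(a)}\,d\theta a=e^{-\pi|(x_w-x_{w'})^*\xi|^2}\leq e^{-c|T^{*i}\xi|^2}.$$
The proportion of such pairs is at most $(\#W)^{-i}$. Since $\omega(T^{*l}\xi)\leq\|T\|^{2(l-i)}|T^{*i}\xi|^2$, we have
$$\int e^{-c|T^{*i}\xi|^2}\omega(T^{*l}\xi)\,d\xi\lesssim e^{\chi i}\|T\|^{2(l-i)}.$$
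The pairs with $w=w'$ contribute $\lesssim(\#W)^{-l}e^{\chi l}$. Therefore, for some $\delta>0$,
$$\int I_l(a)\,d\theta a\lesssim\sum_{i=0}^le^{-\lambda i}\|T\|^{2(l-i)}\lesssim e^{-5\delta l}.$$
By the Borel--Cantelli lemma, almost all $a$ satisfy $I_l(a)\leq e^{-4\delta l}$ for large $l$. Fix such an $a$ with $\beta(a)=\lambda$ and $\kappa(a)=\chi$. Then there is $R$ such that for large $l$,
\begin{equation}\label{flat}
M_a(Rl,l)\leq e^{\lambda Rl-\chi l+\delta l}.
\end{equation}

Define an operator $\U$ by $\U f(z)=e^{-\lambda}\sum_{w\in W}f(T^{-1}(z-x_w(a)))$. It preserves integrals and is bounded on $L^\infty$, and
$$\U^kf(z)=e^{-\lambda k}\sum_{w\in W^k}f(T^{-k}(z-x_w(a))).$$
Let $\varphi\in C_0^\infty(\Rn)$ be non-negative with integral $1$. Put $\psi=\U\varphi-\varphi$ and $g=\U^l\psi$. Then $\widehat g(\xi)=\widehat{\mu_{a,l}}(\xi)\widehat\psi(T^{*l}\xi)$. Since $\widehat\psi(0)=0$, we have $|\widehat\psi(\xi)|^2(1+|\xi|)^{2n}\lesssim\omega(\xi)$. Sobolev's inequality, applied to $g\circ T^l$ on unit cubes, gives
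$$e^{-\chi l}\sum_Q\sup_Q|g|^2\lesssim\int|\widehat g(\xi)|^2(1+|T^{*l}\xi|)^{2n}\,d\xi\lesssim I_l(a),$$
where $Q$ runs over the $l$-cells. The support of $g$ lies in a fixed ball, which meets $\lesssim e^{\chi l}$ such cells. So by the Cauchy--Schwarz inequality,
$$e^{-\chi l}\sum_Q\sup_Q|g|\lesssim e^{-2\delta l}.$$
For every $z$, an $l$-cell contains the point $T^{-Rl}(z-x_w(a))$ for $\lesssim M_a(Rl,l)$ words $w\in W^{Rl}$. Hence by \eqref{flat},
$$\|\U^{(R+1)l}\psi\|_\infty\lesssim e^{-\lambda Rl}M_a(Rl,l)\sum_Q\sup_Q|g|\lesssim e^{-\delta l}.$$

It follows that $\|\U^k\psi\|_\infty\lesssim e^{-ck}$ for all $k$ and some $c>0$. Trivially $\|\nabla\U^k\psi\|_\infty\lesssim e^{Ck}$. Thus
$$\U^k\varphi=\varphi+\sum_{j<k}\U^j\psi$$
converges uniformly to a H\"older continuous function. It also converges weakly to $\mu_a$, so this function is the density of $\mu_a$.

Choose an open ball $D$ such that the density is positive on $\overline D$, and take $\varphi$ supported in $D$. Then $\U^k\varphi>0$ on $\overline D$ for large $k$, which implies \eqref{covering}.
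\end{proof}

We shall use \eqref{covering} in the following way. Let $f_1,\dots,f_M$ be invertible affine contractions with $\overline D\subset\bigcup_jf_j(D)$. Then every point of $D$ lies in images of $D$ under arbitrarily long compositions of the $f_j$, so $D$ is contained in their attractor. By compactness, the inclusion persists under small perturbations of the $f_j$.

\begin{proof}[Proof of Theorem \ref{main}]
For a word $w$ of length $r$ over $\{1,\dots,m\}$ put
$$T_w=T_{w_1}\cdots T_{w_r},\qquad x_w(a)=\sum_{j=1}^rT_{w_1}\cdots T_{w_{j-1}}a_{w_j}.$$
Under either (a) or (b), the number of distinct maps $T_w$ grows at most polynomially in $r$. On the other hand, $\sum_w|\det T_w|=(\sum_i|\det T_i|)^r$ grows exponentially. So for some $r$ there is a set $W$ of words of length $r$, all with the same $T_w=T$, such that $\#W|\det T|>1$. The attractor of the maps $z\mapsto Tz+x_w(a)$, $w\in W$, is contained in $K(a)$.

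We check \eqref{adm}, using the transversality argument of \cite{F,So}. Let $\rho=\max_i\|T_i\|<1/2$. Let $w,w'$ be words over $\{1,\dots,m\}$ of equal length, with first letters $i\neq j$. Put $a_i=y/2$, $a_j=-y/2$, and let the other translations be $0$. Then
$$(x_w-x_{w'})(a)=y+Ey,\qquad \|E\|\leq\rho/(1-\rho)<1.$$
So $x_w-x_{w'}$ has a uniformly bounded right inverse. Two words over $W$ with different first letters have a common prefix of length less than $r$ over $\{1,\dots,m\}$. Their difference $\Phi$ is therefore one of the maps just considered, composed with one of finitely many invertible matrices. This proves \eqref{adm} for $k=0$.

In case (a), let $S(a_1,\dots,a_m)=(Ta_1,\dots,Ta_m)$. Then $T^{-k}\Phi S^k=\Phi$. In case (b), let $S$ be multiplication by $\|T\|$. Then $T^{-k}\Phi S^k$ is $\Phi$ followed by an orthogonal map. In both cases the family is admissible.

Let $G$ be the set of $a$ for which \eqref{covering} holds with some $D$ and $k$. It has full measure by Theorem \ref{density}. The remark preceding this proof gives all the other assertions.
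\end{proof}

\section{Projections and intersections}

We first recall a reduction due to Peres and Shmerkin \cite{PSh}. If $K$ is self-similar with finitely many rotations and $0<s_0<\dim K$, then $K$ contains a set
\begin{equation}\label{homog}
K_0=\Big\{\sum_{j\geq0}\rho^je_j:e_j\in F\Big\},\qquad s:=\dim K_0=\frac{\log\#F}{\log(1/\rho)}>s_0,
\end{equation}
where $F$ is finite and the sets $\rho K_0+e$, $e\in F$, are pairwise disjoint.

Indeed, let $s_0<s_1<\dim K$. For small $t$ there is a $t$-separated subset of $K$ with at least $t^{-s_1}$ points. Enclose each point in a cylinder of $K$ of diameter between $ct$ and $t/3$. These cylinders are disjoint, and the number of different linear parts among them is at most a power of $\log(1/t)$. Keep the cylinders with the most frequent linear part, and pass to an iterate for which the orthogonal part is the identity.

\begin{proof}[Proof of Theorem \ref{proj}]
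Take $K_0\subset K$ as in \eqref{homog} with $s>n+u$. Choose integers $0<r'<r$ with $n/s<r'/r<1-u/s$. Then $K_0=K'+K''$, where $K'$ is formed from the terms whose index $j$ is congruent to one of $0,\dots,r'-1$ modulo $r$, and $K''$ from the remaining terms. We have $\dim K''=s(1-r'/r)>u$.

Let the parameter space be the space of linear maps $P:\R^N\to\Rn$. Let $T$ and $S$ both be multiplication by $\rho^r$, let $W=F^{r'}$, and put
$$x_w(P)=P\Big(\sum_{j<r'}\rho^je_j\Big)\quad\text{for } w=(e_0,\dots,e_{r'-1}).$$
For words with different first letters, $x_w-x_{w'}$ is the map $P\mapsto P(e)$ for a vector $e$ with $1\lesssim|e|\lesssim1$. Thus \eqref{adm} holds. Also $\lambda>0$, because $sr'/r>n$. By Theorem \ref{density} and the remark after it, $P(K')$ contains a ball for every $P$ in an open set of full measure.

For such $P$, choose a small cylinder $K'''$ of $K''$ and a ball $D$ with $D-P(K''')\subset P(K')$. Let $z\in D$. For every $y\in K'''$ there is $x\in K'$ with $P(x+y)=z$. The map $x+y\mapsto y$ is well defined and Lipschitz on $K_0$: if the expansions of two points first differ at the place $j$, then their distance is $\gtrsim\rho^j$, while the distance of their components in $K''$ is $\lesssim\rho^j$. Hence $\dim K\cap P^{-1}\{z\}\geq\dim K'''>u$.
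\end{proof}

\begin{proof}[Proof of Theorem \ref{inter}]
Take $A_0\subset A$ as in \eqref{homog} with $2\dim A_0>n+u$. Apply Theorem \ref{proj} to the self-similar set $A_0\times A_0$ and the maps $P(x,y)=g_1x+g_2y$ with $g_1,g_2\in GL(n)$. If $g=-g_1^{-1}g_2$, then
$$(A_0\times A_0)\cap P^{-1}\{g_1z\}$$
is bi-Lipschitz equivalent to $A_0\cap(g(A_0)+z)$. The map $(g_1,g_2)\mapsto g$ takes an open set of full measure to an open set of full measure.
\end{proof}

\section{Examples}

The first example shows the range covered by Theorem \ref{main} in the simplest case. It also shows that exceptional translations occur and that some restriction on the norms is needed.

\begin{ex}
Let $m=2^n+1$ and $T_ix=\rho x$ with $m^{-1/n}<\rho<1/2$. Then $K(a)$ has interior points for almost all $a$, although $\sum_i|\det T_i|^2<1$. If $a_1=a_2$, only $2^n$ maps remain and $|K(a)|=0$.

If instead $m=2$ and $2^{-1/n}<\rho<1$, then \eqref{det} holds, but $K(a)$ lies in a line for every $a$.
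\end{ex}

The second example, which is well known, shows that Theorem \ref{proj} fails for general compact sets.

\begin{ex}
There is a compact set $K\subset\R^{n+1}$ of positive measure such that $P(K)$ has empty interior for every linear map $P:\R^{n+1}\to\Rn$.
\end{ex}

\begin{proof}
Let $E\subset\R^{n+1}$ be a Borel null set containing a whole line in every direction. Such a set exists by Besicovitch's construction. Let $K$ be a compact set of positive measure in the complement of $E+\mathbb Q^{n+1}$. In every direction, a dense family of parallel lines misses $K$.
\end{proof}

\section{Concluding remarks}

The closest earlier result to Theorem \ref{main} is that of Feng and Feng \cite{FF}. Like Peres and Schlag \cite{PS}, they construct measures of Sobolev dimension greater than $2n$ and deduce continuity of the density. This passage from $L^2$ to $L^\infty$ is where the factor $2$ is lost. Moreira and Yoccoz \cite{MY} obtained intervals at the critical dimension for generic non-linear Cantor sets on the line, by perturbing the maps in many independent ways. Takahashi \cite{Ta} adapted this approach to projections of perturbed planar self-similar sets. Condition \eqref{covering} is a simple form of their recurrence criterion. In Theorem \ref{proj} the set is fixed and only the projection varies.

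For measures on the line, Shmerkin \cite{Sh2} proved a much stronger form of Theorem \ref{exponents}(a), in which typicality of the parameter is replaced by exponential separation. Corso and Shmerkin \cite{CS} extended this to higher dimensions for self-similar systems. Those proofs rest on inverse theorems from additive combinatorics, which are not used here. The idea of splitting off a sparse set of digits as a smoothing convolution factor comes from Shmerkin \cite{Sh1}. Absolute continuity of projections of self-similar and related measures has recently been studied in \cite{ARW} and \cite{JS}.

Hypotheses (a) and (b) of Theorem \ref{main} were used twice. They provide a subsystem with a single linear part, and hence the convolution structure in Theorem \ref{exponents}(b). They also provide cells in the parameter space which are adapted to all cylinders simultaneously, as expressed by \eqref{adm}. I do not know whether \eqref{det} gives interior points for almost all translations when the matrices are arbitrary.

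\end{document}
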